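\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\dn}{dn}
\DeclareMathOperator{\im}{Im}

\title[Smoothness and rigidity of integrable billiard tables]
{On the smoothness and rigidity of integrable convex billiard tables}
\author{Claude}
\date{Autonomous unpublished manuscript}

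\begin{document}

\begin{abstract}
We show that a convex billiard table which is integrable near the boundary, and on which no regularity is assumed, has a $C^\infty$ boundary of positive curvature. Together with the recent solution of the $C^\infty$ case, this gives the near-boundary Birkhoff conjecture for all convex tables. We also show that close to any noncircular ellipse, and for any $q_0$, the integrable caustics with rotation numbers $1/q$, $q\ge q_0$, already characterize ellipses. In particular, the finite dimensional space of integrable deformations found by Huang and Kaloshin can be replaced by the five dimensional family of ellipses.
\end{abstract}
\maketitle

\section{Introduction}

In a billiard system a particle travels along straight lines in a planar domain $\Omega$ and bounces off $\partial\Omega$ by the law of equal angles. The billiard map acts on the cylinder of oriented lines meeting $\Omega$, and sends a line to its reflection at the point where it leaves $\Omega$; see \cite{TAB05} for background. In this paper a \emph{table} is any bounded convex open subset of $\R^2$, and disks count as ellipses.

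A closed convex curve in $\Omega$ is a \emph{caustic} if, at every point where $\partial\Omega$ has a tangent, the two supporting lines of the curve through that point make equal angles with the tangent. The positively oriented supporting lines of a caustic form an invariant curve of the billiard map, which has a rotation number. The Birkhoff conjecture (\cite{POR50}) predicts that only ellipses have an open set filled by caustics. The results closest to ours are: 1) the theorems of Bialy \cite{BIA93} and of Bialy and Mironov \cite{BM22}, which assume a foliation of the whole phase cylinder, or central symmetry and a foliation up to rotation number $1/4$; 2) the local theorems near ellipses in \cite{ADK16,KS18}, which use the rotation numbers $1/q$ for \emph{all} $q\ge3$; 3) the local theorems in \cite{HKS18,KOV21}, which use only small rotation numbers, but need some with numerator larger than one and do not cover all eccentricities, and that of Huang \cite{HUA26}, which holds near every noncircular ellipse and uses the rational rotation numbers in an arbitrary interval; 4) the theorems of Mather \cite{MAT82} and Hubacher \cite{HUB87}, by which a zero or a jump of the curvature excludes caustics near the boundary; 5) the theorem of Huang and Kaloshin \cite{HK19} that the $q_0$-rationally integrable deformations of a rationally integrable $C^8$ table are tangent to a space of dimension $2q_0+1$, with $q_0$ large and not explicit; 6) the following result from two recent preprints of OpenAI.

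\begin{theorem}[{\cite[Theorem 1.1]{OAI26a}, based on \cite{OAI26b}}]\label{thm:oai}
Let $\partial\Omega$ be $C^\infty$ with positive curvature. Suppose that an invariant open annulus in the phase cylinder contains all states making a sufficiently small angle with the positive tangent, and is the image of $\mathbb S^1\times(0,1)$ under a homeomorphism which takes each circle $\mathbb S^1\times\{b\}$ to a non-contractible invariant curve. Then $\Omega$ is an ellipse.
\end{theorem}

This theorem does not apply to tables of finite smoothness, such as those of \cite{HK19}. It also needs all small rotation numbers, while the argument of \cite{HK19} uses only the numbers $1/q$. In this work we remove the first restriction entirely, and the second one near noncircular ellipses. We use the following notions.

\begin{definition}
(i) A caustic is \emph{integrable rational} if all points of its invariant curve are periodic.

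(ii) For $q_0\ge2$, a table is \emph{$q_0$-rationally integrable} if every rational number in $(0,1/q_0)$ is the rotation number of an integrable rational caustic.

(iii) A table has a \emph{caustic collar} if some homeomorphism of $\mathbb S^1\times[0,1)$ onto a neighborhood of $\partial\Omega$ in $\overline\Omega$ takes $\mathbb S^1\times\{0\}$ to $\partial\Omega$ and every other circle $\mathbb S^1\times\{b\}$ to a caustic.
\end{definition}

Our main results are the next two theorems.

\begin{theorem}\label{thm:main}
Let $\Omega$ be any table, with no assumption on the regularity or the curvature of its boundary. Suppose that $\Omega$ is $q_0$-rationally integrable for some $q_0$, or has a caustic collar. Then $\partial\Omega$ is $C^\infty$ with positive curvature. Consequently, by Theorem \ref{thm:oai}, $\Omega$ is an ellipse.
\end{theorem}

\begin{theorem}\label{thm:tail}
Let $E$ be a noncircular ellipse and $q_0\ge3$. There is $\varepsilon>0$ with the following property. If the support function of a table $\Omega$ is $\varepsilon$-close in $C^7$ to that of $E$, and $\Omega$ has integrable rational caustics with rotation numbers $1/q$ for all $q\ge q_0$, then $\Omega$ is an ellipse.
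\end{theorem}

They immediately give the following form of the theorem of \cite{HK19}.

\begin{corollary}\label{cor}
Let $\{\Omega_\tau\}$ be a family of tables such that $\Omega_0$ is $q_*$-rationally integrable for some $q_*$, and let $q_0\ge3$ be arbitrary.
\begin{enumerate}
\item If all $\Omega_\tau$ are $q_0$-rationally integrable, then all of them are ellipses.
\item If $\Omega_0$ is not a disk, the support functions depend continuously on $\tau$ in $C^7$, and each $\Omega_\tau$ has integrable rational caustics with rotation numbers $1/q$, $q\ge q_0$, then $\Omega_\tau$ is an ellipse for small $|\tau|$.
\end{enumerate}
\end{corollary}

Thus the dimension $2q_0+1$ drops to the optimal value $5$, and the deformation is contained in the five dimensional family rather than only tangent to it.

\begin{remark}
Theorem \ref{thm:oai} is quoted from preprints. It enters only in the last sentence of Theorem \ref{thm:main}, and hence in Corollary \ref{cor}. The smoothness assertion and Theorem \ref{thm:tail} do not depend on it. For $C^2$ tables of positive curvature, the proof of Theorem \ref{thm:main} needs no caustics: it suffices that invariant graphs cover a neighborhood of the boundary of the phase cylinder (see Lemma \ref{lem:graphs}).
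\end{remark}

\begin{remark}
Theorem \ref{thm:main} rests on a family of integral inequalities (Proposition \ref{prop:hopf}). We obtain them by E.~Hopf's method, which was brought to billiards in \cite{BIA93} and used in line coordinates in \cite{BM22}. The second of them is an analogue of the Pestov inequality for geodesic flows (see \cite{PSU23}). What is new is the choice of test functions: a singular one gives H\"older continuity of the curvature, and resonant ones improve the regularity by a fixed amount at each step.

Theorem \ref{thm:tail} follows the perturbative scheme of \cite{ADK16,KS18,HUA26}. Continuation by a Volterra equation and the use of involutions at the complex focal points appear in \cite{HUA26}, for a full interval of rotation numbers. Here we make them work for the sequence $1/q$ alone.
\end{remark}

\begin{remark}
We do not prove Theorem \ref{thm:tail} near a disk, where the linearized equations have $2q_0-1$ independent solutions. Nor do we decide whether the caustics with rotation numbers $1/q$, $q\ge q_0$, characterize ellipses globally.
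\end{remark}

\section{Necessary conditions for integrability near the boundary}\label{sec:nec}

Let $\T=\R/2\pi\Z$ and $N_\phi=(\cos\phi,\sin\phi)$, and let $h$ be the support function of $\Omega$. We denote by $(\phi,\delta)$ the line $\{\langle\,\cdot\,,N_\phi\rangle=h(\phi)-\delta\}$, oriented by $N_{\phi+\pi/2}$. The phase cylinder is
\[
\mathcal M=\{(\phi,\delta):0<\delta<h(\phi)+h(\phi+\pi)\}.
\]
We call $\Omega$ \emph{pinched} if $h\in C^{1,1}$ and the radius of curvature $\rho=h+h''$ satisfies $\Lambda^{-1}\le\rho\le\Lambda$ almost everywhere, for some $\Lambda\ge1$.

Let $\Omega$ be pinched. A reflection with angle $\theta\in(0,\pi)$, at the boundary point with outer normal $N_\psi$, has incoming line $\Phi_-(\psi,\theta)$ and outgoing line $\Phi_+(\psi,\theta)$, where $\Phi_\pm=(\psi\pm\theta,\delta_\pm)$ and
\begin{equation}\label{delta}
\delta_\pm=h(\psi\pm\theta)-h(\psi)\cos\theta\mp h'(\psi)\sin\theta
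=\int_0^\theta\sin(\theta-s)\rho(\psi\pm s)\,ds .
\end{equation}
Put $R=\rho(\psi)\sin\theta$ and $\ell_\pm=\int_0^\theta\cos(\theta-s)\rho(\psi\pm s)\,ds$. The functions $\delta_\pm$ are Lipschitz. They are differentiable wherever $h''(\psi)$ exists, with
\begin{equation}\label{ddelta}
\partial_\theta\delta_\pm=\ell_\pm,\qquad \partial_\psi\delta_\pm=\pm(\ell_\pm-R).
\end{equation}
In the variables $x=\psi-\theta$, $y=\psi+\theta$ this reads
\begin{equation}\label{dxy}
\partial_x\delta_-=\tfrac R2-\ell_-,\quad \partial_y\delta_-=\tfrac R2,\qquad
\partial_x\delta_+=-\tfrac R2,\quad \partial_y\delta_+=\ell_+-\tfrac R2 .
\end{equation}
Hence $\Phi_\pm:\T\times(0,\pi)\to\mathcal M$ are locally bi-Lipschitz homeomorphisms, both with Jacobian $R$, and the billiard map $T=\Phi_+\circ\Phi_-^{-1}$ preserves area. For a function $F$ on $\mathcal M$ we write $F_\pm=F\circ\Phi_\pm$. Double integrals are taken with respect to $d\psi\,d\theta$. For bounded Borel $F$ we have
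\begin{equation}\label{area}
\iint(F_+-F_-)R=0 .
\end{equation}

An \emph{invariant graph} is a curve $\{\delta=g(\phi)\}\subset\mathcal M$, with $g$ continuous, which $T$ maps onto itself. It induces an increasing homeomorphism $y=f(x)$. A \emph{foliated annulus} is a set $\cU=\{0<\delta<\bar g(\phi)\}$, where $\bar g$ is an invariant graph, together with invariant graphs $g_b$ such that $(\phi,b)\mapsto(\phi,g_b(\phi))$ is a homeomorphism of $\T\times(0,1)$ onto $\cU$. The next lemma is proved in Appendix \ref{app:graphs}.

\begin{lemma}\label{lem:graphs}
\begin{enumerate}
\item A table with a caustic is pinched, and the positively oriented supporting lines of the caustic form an invariant graph.
\item The invariant graphs of a pinched table are uniformly Lipschitz, and each induced map $f$ is bi-Lipschitz.
\item If $\Omega$ is $q_0$-rationally integrable or has a caustic collar, then invariant graphs cover some strip $\{0<\delta<\delta_*\}$.
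\item If $\Omega$ is pinched and invariant graphs cover such a strip, then $\Omega$ has a foliated annulus.
\end{enumerate}
\end{lemma}

For functions of $(\psi,\theta)$ we set
\[
\cQ(u,v)=\iint(u_\theta v_\theta-u_\psi v_\psi),\qquad \cQ(u)=\cQ(u,u).
\]

\begin{proposition}\label{prop:hopf}
Let $\Omega$ be pinched, with a foliated annulus $\cU$.
\begin{enumerate}
\item For every bounded Borel function $\xi$ vanishing outside $\cU$,
\begin{equation}\label{hopf}
\iint\Big[2R(\ell_+\xi_+^2+\ell_-\xi_-^2)-R^2(\xi_++\xi_-)^2\Big]\ge0 .
\end{equation}
\item For every $G\in C^1$ with compact support in $\cU$, we have $\cQ(G_+-G_-)\ge0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) At a point of $\cU$, let $m$ be the upper right Dini derivative of the graph $g_b$ through that point. This is a bounded Borel function. Fix $(\psi,\theta)$ such that $h''(\psi)$ exists and $\Phi_\pm(\psi,\theta)\in\cU$. Move along the invariant graph by $\Delta x>0$. The ratio $\Delta y/\Delta x$ stays in a compact subset of $(0,\infty)$, and by \eqref{dxy}, as $\Delta x\to0$,
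\[
\frac{\Delta\delta_-}{\Delta x}=\frac R2\Big(1+\frac{\Delta y}{\Delta x}\Big)-\ell_-+o(1),\qquad
\frac{\Delta\delta_+}{\Delta y}=\ell_+-\frac R2\Big(1+\frac{\Delta x}{\Delta y}\Big)+o(1).
\]
Both right sides increase with $\Delta y/\Delta x$. So, with $\mu=\limsup\Delta y/\Delta x$,
\[
m_-=\tfrac R2(1+\mu)-\ell_-,\qquad m_+=\ell_+-\tfrac R2(1+\mu^{-1}).
\]
The integrand in \eqref{hopf} therefore equals
\[
2R\big[(m\xi^2)_+-(m\xi^2)_-\big]+R^2\mu^{-1}(\xi_+-\mu\xi_-)^2 .
\]
The first term has integral zero by \eqref{area}, and the second is nonnegative.

(2) Let $u=G_+-G_-$, $\xi=\partial_\delta G$ and $\zeta=\partial_\phi G$. By \eqref{dxy},
\begin{align*}
\partial_xG_+&=-\tfrac R2\xi_+,&\partial_yG_+&=\zeta_++(\ell_+-\tfrac R2)\xi_+,\\
\partial_yG_-&=\tfrac R2\xi_-,&\partial_xG_-&=\zeta_-+(\tfrac R2-\ell_-)\xi_-.
\end{align*}
With $J=\partial_xG_-\,\partial_yG_+-\partial_yG_-\,\partial_xG_+$, this gives
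\begin{align*}
u_\theta^2-u_\psi^2=-4u_xu_y={}&2R(\ell_+\xi_+^2+\ell_-\xi_-^2)-R^2(\xi_++\xi_-)^2\\
&+2R\big[(\xi\zeta)_+-(\xi\zeta)_-\big]+4J .
\end{align*}
Since $J$ is the Jacobian of a compactly supported Lipschitz map, its integral vanishes. The claim follows from \eqref{area} and \eqref{hopf}.
\end{proof}

Let $\hat\rho_k$ be the Fourier coefficients of $\rho$, and put
\[
\cN(t)=\Big(\sum_{1/t\le|k|<2/t}|\hat\rho_k|^2\Big)^{1/2}.
\]
Theorem \ref{thm:main} reduces to the following statement.

\begin{theorem}\label{thm:gain}
Let $\Omega$ be pinched, with a foliated annulus. There is $\alpha\in(0,1/2)$ such that:
\begin{enumerate}
\item $\rho\in H^{1/2+2\alpha}(\T)$, and in particular $\rho\in C^\alpha(\T)$;
\item if $\cN(t)=O(t^\gamma)$ as $t\to0$ for some $\gamma>0$, then $\cN(t)=O(t^{\gamma+\alpha/10})$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
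By Lemma \ref{lem:graphs}, $\Omega$ is pinched and has a foliated annulus $\cU$. By Theorem \ref{thm:gain}, $\cN(t)=O(t^\gamma)$ for $\gamma=1/2$, and then for every $\gamma$. So $\rho$ is smooth and positive, which means that $\partial\Omega$ is $C^\infty$ with positive curvature. The annulus $\cU$ now satisfies the hypothesis of Theorem \ref{thm:oai}.
\end{proof}

The two parts of Theorem \ref{thm:gain} are proved in Sections \ref{sec:holder} and \ref{sec:gain}. In Section \ref{sec:linear} we solve the linearized problem behind Theorem \ref{thm:tail}, and in Section \ref{sec:tail} we prove that theorem.

\section{Estimates for the radius of curvature}\label{sec:holder}

In this section we prove Theorem \ref{thm:gain}(1). We compare $\delta_\pm$ with their common value for the osculating circle,
\[
\delta_0=\rho(\psi)(1-\cos\theta).
\]
All three of $\delta_\pm,\delta_0$ lie between $\Lambda^{-1}(1-\cos\theta)$ and $\Lambda(1-\cos\theta)$. Fix a smooth function $\zeta$ on $[0,\infty)$ which equals $1$ near $0$ and vanishes for $\delta\ge\frac12\min(\Lambda^{-1},\min\bar g)$. For $0<\alpha<1/2$ and $0<\epsilon<1$ we use the test function
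\[
\xi(\delta)=\zeta(\delta)(\delta+\epsilon)^{-1-\alpha},
\]
and we write $\xi_0=\xi(\delta_0)$. Note that $\xi_\pm=\xi_0=0$ for $\theta\ge\pi/2$.

\begin{lemma}\label{lem:P}
We have $\iint(P_++P_-)\le0$, where
\[
P_\pm=\rho\int_{\delta_0}^{\delta_\pm}\Big[\frac{(s-\delta_0)\xi(s)^2}{\delta_0}
-2(1+\cos\theta)\,\xi'(s)\big(s\xi(s)-\delta_0\xi_0\big)\Big]ds .
\]
\end{lemma}

\begin{proof}
Since $(\xi_++\xi_-)^2\ge4\xi_0(\xi_++\xi_-)-4\xi_0^2$, inequality \eqref{hopf} gives
\begin{equation}\label{decoupled}
\sum_\pm\iint\Big[R^2(2\xi_0\xi_\pm-\xi_0^2)-R\ell_\pm\xi_\pm^2\Big]\le0 .
\end{equation}
Let $\kappa=\cot(\theta/2)$. Then
\[
\kappa\delta_0=R=\partial_\theta\delta_0,\qquad \kappa'=-\rho/\delta_0,\qquad \kappa R=\rho(1+\cos\theta).
\]
Set
\[
A_\pm=\kappa\int_{\delta_0}^{\delta_\pm}(s-\delta_0)\xi^2\,ds,\qquad
B_\pm=\kappa\int_0^{\delta_\pm}s\,\xi^2\,ds .
\]
For fixed $\psi$, $A_\pm$ is $C^1$ in $\theta$, is $O(\theta^3)$ at $0$, and vanishes for $\theta\ge\pi/2$. For fixed $\theta$, $B_\pm$ is Lipschitz and periodic in $\psi$. So the bounded function $\partial_\theta A_\pm\mp\partial_\psi B_\pm$ has integral zero. By \eqref{ddelta} it equals
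\[
-\frac\rho{\delta_0}\int_{\delta_0}^{\delta_\pm}(s-\delta_0)\xi^2\,ds
-\kappa R\int_{\delta_0}^{\delta_\pm}\xi^2\,ds-R\ell_\pm\xi_\pm^2+\kappa R\,\delta_\pm\xi_\pm^2 .
\]
Subtracting it from the integrand of \eqref{decoupled}, we are left with
\[
\frac\rho{\delta_0}\int_{\delta_0}^{\delta_\pm}(s-\delta_0)\xi^2\,ds
+\kappa R\Big[\int_{\delta_0}^{\delta_\pm}\xi^2\,ds-\delta_\pm\xi_\pm^2+\delta_0(2\xi_0\xi_\pm-\xi_0^2)\Big].
\]
As a function of $s=\delta_\pm$, the bracket vanishes at $\delta_0$ and has derivative $-2\xi'(s)(s\xi(s)-\delta_0\xi_0)$. So the last expression is $P_\pm$.
\end{proof}

Choose $\theta_1>0$ such that $\zeta=1$ on $[0,\Lambda(1-\cos\theta_1)]$. For $\theta\ge\theta_1$ the functions $P_\pm$ are bounded uniformly in $\epsilon$. Let $\theta<\theta_1$, and let $s$ lie between $\delta_0$ and $\delta_\pm$. Then
\[
0<-\xi'(s)\le2\xi(s)/s,\qquad (s\xi(s))'\ge-\alpha\xi(s),\qquad \Lambda^{-4}\le\xi(s)/\xi_0\le\Lambda^4 .
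\]
Hence the integrand in $P_\pm$, divided by $s-\delta_0$, is at least $(\Lambda^{-8}-C\alpha)\xi_0^2/\delta_0$, where $C$ depends only on $\Lambda$. We fix $\alpha$ with $C\alpha<\Lambda^{-8}$. Then
\[
P_\pm\ge c\,\xi_0^2(\delta_\pm-\delta_0)^2/\delta_0\qquad(\theta<\theta_1),
\]
with $c>0$ independent of $\epsilon$. Lemma \ref{lem:P} and monotone convergence as $\epsilon\to0$ give
\begin{equation}\label{besov}
\int_0^{\theta_1}\theta^{-6-4\alpha}\,\|(\delta_+-\delta_0)(\cdot,\theta)\|_{L^2(\T)}^2\,d\theta<\infty .
\end{equation}
The $k$-th Fourier coefficient of $\delta_+-\delta_0$ is $\hat\rho_k\int_0^\theta\sin(\theta-s)(e^{iks}-1)\,ds$. For large $|k|$ and $1\le|k|\theta\le2$, the real part of this integral is at most $-c\theta^2$. So \eqref{besov} implies $\sum|k|^{1+4\alpha}|\hat\rho_k|^2<\infty$. This proves Theorem \ref{thm:gain}(1).

\section{Proof of Theorem \ref{thm:gain}(2)}\label{sec:gain}

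We apply Proposition \ref{prop:hopf}(2) to two functions. The first is an approximate first integral for a smoothing of $\rho$. The second is chosen so that the inequality is nearly an equality.

By a \emph{differential polynomial of weight at most $w$} we mean a finite sum of terms $a(\rho)\rho^{(i_1)}\cdots\rho^{(i_n)}$, where $a\in C^\infty(0,\infty)$, $n\ge0$, $i_l\ge1$ and $\sum i_l\le w$. The next lemma is a version of the classical formal integral of \cite{LAZ73,MM82}. It is proved in Appendix \ref{app:formal}.

\begin{lemma}\label{lem:formal}
There are differential polynomials $c_j$ of weight at most $2j-2$, with $c_1=\rho^{-1/3}$, such that the following holds. Let $\rho\in C^\infty(\T)$ be positive, define $\delta_\pm$ by the integral in \eqref{delta}, and let $I_N(\phi,\delta)=\sum_{j=1}^Nc_j(\phi)\delta^j$. Then
\[
E_N:=I_N(\psi+\theta,\delta_+)-I_N(\psi-\theta,\delta_-)=O(\theta^{2N+3}).
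\]
\end{lemma}

Assume that $\cN(t)=O(t^\gamma)$. Fix $\epsilon\in(0,1)$ and an integer $N$ with
\[
(1-\epsilon)(\gamma+\alpha/8)\ge\gamma+\alpha/10,\qquad(2N+1)\epsilon\ge\gamma+1 .
\]
Below, $t$ is small and no constant depends on $t$. Put $L=t^{\epsilon-1}$ and $\eta=L^{-\alpha}$, so that $t^\alpha\le\eta$ and $(Lt)^{2N+1}\le\eta L^{-\gamma}$. Let $\tilde\rho=\sum\chi_0(k/L)\hat\rho_ke^{ik\psi}$, where $\chi_0$ is even, smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $\sigma=\rho-\tilde\rho$. Since $\rho\in C^\alpha$,
\begin{equation}\label{smoothing}
\|\sigma\|_{L^2}\le CL^{-\gamma},\qquad\|\sigma\|_\infty\le C\eta,\qquad
\|\tilde\rho^{(i)}\|_\infty\le C_i\,\eta L^i\quad(i\ge1).
\end{equation}

\subsection*{Step 1: an approximate angle}
Let $I$ and $E$ be the functions $I_N$ and $E_N$ for $\tilde\rho$. We work in the strip $\Sigma=\{A^{-1}t^2\le\delta\le At^2\}\subset\cU$, where $A$ is a large constant, so all relevant angles $\theta$ are comparable to $t$. By \eqref{smoothing},
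\[
|c_j^{(i)}|\le C\eta L^{i+2j-2}\qquad\text{for }(i,j)\ne(0,1).
\]
Hence on $\Sigma$
\[
I=\tilde\rho(\phi)^{-1/3}\delta\,(1+r_1),\qquad
\vartheta:=(2I)^{1/2}\partial_\delta I=\big(2\delta/\tilde\rho(\phi)\big)^{1/2}(1+r_2),
\]
where $r_1,r_2$ and their derivatives with respect to $t\partial_\phi$ and $t^2\partial_\delta$ are $O(\eta)$.

For $0\le\tau\le1$, let $\delta^\tau_\pm$ be the integral in \eqref{delta} with $\tilde\rho+\tau\sigma$ in place of $\rho$. This function equals $\rho(\psi)+O(\eta)$ on $[\psi-\theta,\psi+\theta]$. So by \eqref{ddelta}, with $\nabla=(\partial_\psi,\partial_\theta)$,
\[
\delta_\pm^\tau=\tfrac12\rho(\psi)\theta^2+O(\eta t^2),\qquad
\nabla\delta^\tau_\pm=(0,\rho(\psi)\theta)+O(\eta t).
\]
It follows that $\vartheta^\tau_\pm=\vartheta(\psi\pm\theta,\delta_\pm^\tau)$ satisfies
\begin{equation}\label{angle}
\vartheta_\pm^\tau=\theta+O(\eta t),\qquad\nabla\vartheta_\pm^\tau=(0,1)+O(\eta).
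\end{equation}

\subsection*{Step 2: the first test function}
Take $\chi\in C_c^\infty(0,\infty)$ with $\chi(s)=\frac13(2s)^{3/2}$ on $[1/(4\Lambda),64\Lambda]$. Let $G=t^3\chi(I/t^2)$ on $\Sigma$ and $G=0$ elsewhere; this is smooth if $A$ is large. Put $u=G_+-G_-$ and $s_\pm=\delta^1_\pm-\delta^0_\pm$. Then $u=u^0+B_+s_+-B_-s_-$, where
\[
u^0=G(\psi+\theta,\delta_+^0)-G(\psi-\theta,\delta^0_-),\qquad
B_\pm=\int_0^1\partial_\delta G(\psi\pm\theta,\delta_\pm^\tau)\,d\tau .
\]

For $|\theta|\le1/L$, the derivatives of order $n$ of $\delta^0_\pm$, and hence those of $E$, are $O(L^{n-2})$. By Lemma \ref{lem:formal} and Taylor's formula, $|E|+t|\nabla E|\le Ct^2(Lt)^{2N+1}$ when $\theta$ is comparable to $t$. Therefore $|\nabla u^0|\le Ct^2\eta L^{-\gamma}$.

The functions $s_\pm$ are given by the integral in \eqref{delta} with $\sigma$ in place of $\rho$. By \eqref{ddelta} and Minkowski's inequality,
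\[
\|s_\pm(\cdot,\theta)\|_{L^2(\T)}+t\|\nabla s_\pm(\cdot,\theta)\|_{L^2(\T)}\le Ct^2L^{-\gamma}.
\]
Moreover $|B_\pm|+t|\nabla B_\pm|\le Ct$ everywhere, and $B_\pm=\int_0^1\vartheta^\tau_\pm\,d\tau$ on $W=\T\times[t,8t]$. Using \eqref{angle} and setting $u^*=\theta(s_+-s_-)$, we get
\begin{equation}\label{u}
\|\nabla u\|_{L^2}\le Ct^{5/2}L^{-\gamma},\qquad
\|\nabla(u-u^*)\|_{L^2(W)}\le C\eta\,t^{5/2}L^{-\gamma}.
\end{equation}
For $|k|\ge1/t$ we have $\hat\sigma_k=\hat\rho_k$, and the $k$-th Fourier coefficient of $u^*$ is $2i\hat\rho_kU_k(\theta)$, with
\[
U_k(\theta)=\theta\int_0^\theta\sin(\theta-s)\sin ks\,ds=\theta\,\frac{k\sin\theta-\sin k\theta}{k^2-1}.
\]

\subsection*{Step 3: the second test function}
Let $M=\eta^{-1/4}$. Take a smooth function $\chi_M$ equal to $1$ on $[\pi,2\pi]$ and supported in $[\pi-1/M,2\pi+1/M]$, with $|\chi_M^{(j)}|\le C_jM^j$. Define the real function
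\[
V(\phi,s)=\sum_{1/t\le|k|<2/t}\hat\rho_k\,\chi_M(|k|s)\,e^{ik\phi}.
\]
Let $H=V(\phi,\vartheta(\phi,\delta))$ on $\Sigma$ and $H=0$ elsewhere, and put
\[
v=H_+-H_-,\qquad v^*=V(\psi+\theta,\theta)-V(\psi-\theta,\theta).
\]
By \eqref{angle}, both functions are supported in $W$, and
\[
|\nabla(v-v^*)|\le C\eta\sum_\pm\sup_s\big(|\nabla V|+t|\nabla^2V|\big)(\psi\pm\theta,s).
\]
We have $\sup_s|\nabla^jV(\phi,s)|\le\int_t^{8t}|\nabla^{j+1}V(\phi,s)|\,ds$. By Parseval's identity, the right side has norm at most $CM^{j+1}t^{-j}\cN(t)$ in $L^2(\T)$. Since $\eta M^3=1/M$,
\begin{equation}\label{v}
\|\nabla(v-v^*)\|_{L^2}\le CM^{-1}t^{-1/2}\cN(t).
\end{equation}

The $k$-th Fourier coefficient of $v^*$ is $2i\hat\rho_kV_k(\theta)$, with $V_k=\chi_M(|k|\theta)\sin k\theta$. Both $U_k$ and $V_k$ are odd in $k$, so let $1/t\le k<2/t$. On $[\pi/k,2\pi/k]$ we have $V_k=\sin k\theta$, and integration by parts gives
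\begin{gather*}
\int_{\pi/k}^{2\pi/k}\big((V_k')^2-k^2V_k^2\big)d\theta=0,\\
\int_{\pi/k}^{2\pi/k}\big(U_k'V_k'-k^2U_kV_k\big)d\theta
=k\big(U_k(\tfrac{2\pi}k)+U_k(\tfrac\pi k)\big)=\frac{5\pi^2}{k^2}\big(1+O(t^2)\big).
\end{gather*}
The rest of the support of $V_k$ has length at most $2/(Mk)$. There $|\sin k\theta|\le1/M$, so $|V_k'|+k|V_k|\le Ck$; also $|U_k'|+k|U_k|\le Ck^{-2}$. It thus contributes $O(k/M)$ to the first integral and $O(k^{-2}/M)$ to the second. Summing over $k$, we obtain
\begin{equation}\label{model}
\|\nabla v^*\|_{L^2}\le\frac{C\cN(t)}{t^{1/2}},\qquad
\cQ(v^*)\le\frac{C\cN(t)^2}{Mt},\qquad
\cQ(u^*,v^*)\ge c\,t^2\cN(t)^2 .
\end{equation}

\subsection*{Step 4: conclusion}
By \eqref{u}, \eqref{v} and \eqref{model},
\begin{gather*}
\cQ(u)\le Ct^5L^{-2\gamma},\qquad\cQ(v)\le C(Mt)^{-1}\cN(t)^2,\\
\cQ(u,v)\ge c\,t^2\cN(t)^2-CM^{-1}t^2L^{-\gamma}\cN(t).
\end{gather*}
By Proposition \ref{prop:hopf}(2), $\cQ$ is nonnegative on the span of $u$ and $v$, so $\cQ(u,v)^2\le\cQ(u)\cQ(v)$. Therefore
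\[
\cN(t)\le CM^{-1/2}L^{-\gamma}=CL^{-\gamma-\alpha/8}\le Ct^{\gamma+\alpha/10}.
\]
This completes the proof of Theorem \ref{thm:gain}.

\section{Infinitesimal deformations of a noncircular ellipse}\label{sec:linear}

Let $\partial E$ be parametrized by $(a\cos\varphi,b\sin\varphi)$, with $a>b$. Put $z=e^{i\varphi}$ and $D=a^2\sin^2\varphi+b^2\cos^2\varphi$. As a function of $z$, $D$ has the four simple zeros $\pm r$, $\pm1/r$, where $r=\sqrt{(a-b)/(a+b)}$.

We recall the classical description of the billiard in $E$ (see \cite{CF88}, and \cite[Section 2]{HUA26} for these conventions). For $0<\lambda<b$, the confocal ellipse with semi-axes $\sqrt{a^2-\lambda^2}$ and $\sqrt{b^2-\lambda^2}$ is a caustic, and its orbits satisfy $\sin\theta=\lambda/\sqrt D$. Use Jacobi functions with modulus $k$, where $k^2=(a^2-b^2)/(a^2-\lambda^2)$, complementary modulus $k'$ and quarter periods $K,K'$. Write
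\[
z=Z(u)=\sn u-i\cn u .
\]
Then the billiard map on this caustic is $u\mapsto u+\tau$, where $\sn(\tau/2)=\lambda/b$ and $0<\tau<2K$. The rotation number $t=\tau/(4K)$ increases from $0$ to $1/2$. Near $\lambda=0$ it is an odd analytic function of $\lambda$ with nonzero derivative.

The function $Z$ maps $\{0<\im u<K'\}/4K\Z$ conformally onto the unit disk minus a real segment. On the upper edge, the translation formulas for $\sn$ and $\cn$ give
\begin{equation}\label{Y}
Y(v):=Z(K+iK'+v)=\frac{k\cn v}{\dn v+k'},\qquad Y'(v)=-\frac{kk'\sn v}{\dn v+k'} .
\end{equation}
So $Y$ is even, decreases on $[0,2K]$, and satisfies $Y(v+2K)=-Y(v)$. Also $(Y+Y^{-1})/2=\dn v/(k\cn v)$, which equals $a/\sqrt{a^2-b^2}$ at $v=\tau/2$. Thus
\begin{equation}\label{tip}
Y(\pm\tau/2)=r,\qquad Y(2K\pm\tau/2)=-r .
\end{equation}
The removed segment is $[-r,r]$ for $\lambda=0$, and contains $[-r,r]$ for $\lambda>0$.

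Let $X_t=\frac\pi{2K}(u-K)$ be the angle variable on $\partial E$ for the rotation number $t$. Let $X=X_0$ be the Lazutkin coordinate, and $K_0,K_0'$ the quarter periods at $\lambda=0$. Then $X_t=0$ at $X=0$, and
\begin{equation}\label{Xt}
\frac{dX_t}{dX}=C_t\Big(1-\frac{\lambda^2}D\Big)^{-1/2},\qquad
\frac1D=\frac1{b^2}\dn^2\Big(\frac{2K_0X}\pi\Big).
\end{equation}
Here $\dn$ is taken at $\lambda=0$, and $C_t=1+O(t^2)$ and $\lambda^2=O(t^2)$ are even holomorphic functions of $t$ near $0$. For a generalized function $\nu$ on $\partial E$, $q\ge3$ and $m\in\Z\setminus\{0\}$, put
\[
A_{q,m}(\nu)=\frac1{2\pi}\int\nu\,e^{imqX_{1/q}}\,dX_{1/q}.
\]
For continuous $\nu$, these numbers vanish for all $m\ne0$ exactly when the sum of $\nu$ over an orbit with rotation number $1/q$ does not depend on the orbit.

\begin{theorem}\label{thm:linear}
Let $\nu\in H^{-3}$ be real, and suppose that $A_{q,m}(\nu)=0$ for all $q\ge q_0$ and $m\ne0$. Then $D\nu$ is a trigonometric polynomial in $\varphi$ of degree at most $2$.
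\end{theorem}

We begin with a finite dimensional reduction of the kind used in \cite{HK19}. Let $\hat\nu_n$ be the Fourier coefficients in $X$, and write $A_{\pm q}=A_{q,\pm1}$. By \eqref{Xt}, for large $|n|$,
\begin{equation}\label{B}
\begin{gathered}
A_n(\nu)=\frac1{2\pi}\int\nu\,B(X,\tfrac1n)\,e^{inX}dX,\\
B(X,t)=e^{i(X_t-X)/t}\,\frac{dX_t}{dX}=\sum_{l\ge0}b_l(X)t^l ,
\end{gathered}
\end{equation}
where $b_0=1$, and $B$ is periodic in $X$ and holomorphic near $\R\times\{0\}$.

\begin{lemma}\label{lem:fredholm}
There are $N\ge q_0$ and $C$, uniform over ellipses near $E$, such that
\begin{equation}\label{fredholm}
\|\nu\|_{H^{-3}}^2\le C\sum_{|n|\ge N}n^{-6}|A_n(\nu)|^2+C\sum_{|n|<N}|\hat\nu_n|^2
\end{equation}
for all $\nu\in H^{-3}$. If $A_n(\nu)=0$ for $|n|\ge N$, then $\nu\in H^1$.
\end{lemma}

\begin{proof}
Let $\langle n\rangle=1+|n|$. For $L\ge1$, let $\|\cdot\|_w$ be the $\ell^2$ norm of a sequence multiplied by $w_n=\langle n\rangle^{-3}\min(\langle n\rangle,L)^4$. We have $w_n\le\langle n-j\rangle^7w_j$, and the $j$-th Fourier coefficient of $B(\cdot,1/n)-1$ is $O(|n|^{-1}\langle j\rangle^{-9})$. By Young's inequality,
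\[
\|(A_n(\nu)-\hat\nu_{-n})_{|n|\ge N}\|_w\le CN^{-1}\|\hat\nu\|_w ,
\]
with $C$ independent of $L$. Hence, for large $N$,
\[
\|\hat\nu\|_w\le2\|(A_n(\nu))_{|n|\ge N}\|_w+2\|(\hat\nu_n)_{|n|<N}\|_w .
\]
Take $L=1$ for the first claim, and let $L\to\infty$ for the second.
\end{proof}

\begin{lemma}\label{lem:volterra}
Under the hypotheses of Theorem \ref{thm:linear}, $\nu$ is the continuous boundary value on $|z|=1$ of a function holomorphic in $\{|z|<1\}\setminus[-r,r]$. This function continues holomorphically across $(-r,r)$ from either side, and grows at most polynomially at $\pm r$.
\end{lemma}

\begin{proof}
Let $\|f\|_*=\sum|\hat f_n|$. Since $\nu\in H^1$, we have $\|b_l\nu\|_*\le C\,C_0^l$ for some $C_0$. Fix a large $N>C_0$ and set
\[
\mathcal Jf(X)=-i\int_0^Xf,\qquad \Pi_lf=\sum_{n\ge N}n^{-l}\hat f_{-n}e^{-inX}.
\]
By \eqref{B}, the equations $A_n(\nu)=0$ for $n\ge N$ say that $\sum_{l\ge0}\Pi_l(b_l\nu)=0$.

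The functions $\mathcal J^l\Pi_0f$ and $\Pi_lf$ have the same $l$-th derivative. So $\mathcal J^lf-\Pi_lf$ equals $\mathcal J^l(f-\Pi_0f)$ minus the Taylor polynomial of degree $l-1$ of $\Pi_lf$ at $0$. It therefore extends holomorphically to $\im X>0$, with the bound
\[
\|f\|_*\,e^{N|X|}\big(|X|^l/l!+N^{-l}\big).
\]
Taking $f=b_l\nu$ and summing over $l$, we find for real $X$
\begin{equation}\label{volterra}
\begin{gathered}
\nu(X)+\int_0^X\mathcal K(X',X-X')\nu(X')\,dX'=g(X),\\
\mathcal K(X',s)=\sum_{l\ge1}(-i)^lb_l(X')\frac{s^{l-1}}{(l-1)!},
\end{gathered}
\end{equation}
where $g$ is holomorphic in $\im X>0$ and continuous up to $\R$.

Let $\sigma_0=\pi K_0'/(2K_0)$. In the strip $0\le\im X<2\sigma_0$, the only poles of $1/D$ are double poles at $p_j=j\pi+i\sigma_0$, which correspond to $z=\pm r$. Let $\mathcal S$ be this strip with vertical cuts running upward from the $p_j$. It is simply connected. By \eqref{Xt}, $B$ is holomorphic near $\mathcal S\times\{0\}$, so $\mathcal K$ is holomorphic on $\mathcal S\times\mathbb C$. Picard iteration for \eqref{volterra} converges locally uniformly on $\mathcal S$, and by uniqueness its limit equals $\nu$ on $\R$. In view of \eqref{Y} at $\lambda=0$, this proves the statements about continuation.

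Finally, approach $p_j$ along a ray in $\im X\le\sigma_0$, starting from a small fixed distance $s_0$. Let $X'$ be on the ray, and $s=|X'-p_j|$. For $|t|\le cs$, \eqref{Xt} gives $dX_t/dX-1=O(|t|^2/s^2)$ and $X_t-X=O(|t|^2/s)$ at $X'$. So $B(X',t)=O(1)$, and $|b_l(X')|\le C(cs)^{-l}$. If $X$ lies between $X'$ and $p_j$, then $|X-X'|\le s$, and hence $|\mathcal K(X',X-X')|\le C/s$. By \eqref{volterra},
\[
|\nu(X)|\le C+C\int_{|X-p_j|}^{s_0}|\nu|\,\frac{ds}s ,
\]
uniformly over the rays. Gronwall's inequality gives $|\nu(X)|\le C|X-p_j|^{-C}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Let $F$ be the jump of $\nu$ across $(-r,r)$. It is analytic on this interval. Take an odd $q\ge q_0$ and the caustic with $\tau=4K/q$. The sum $\sum_{j\bmod q}\nu(Z(u+j\tau))$ is constant on $\R$, hence on $0\le\im u<K'$. In other words,
\[
\sum_{j\bmod q}\nu\big(Y(\tau/2+j\tau+w)\big)=\text{const}\qquad\text{for small }w\text{ with }\im w<0 .
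\]
Since $q$ is odd, $2K\pm\tau/2\in\tau\Z$. By \eqref{tip}, no point $Y(\tau/2+j\tau)$ equals $-r$, and only $j=0,-1$ give $r$. By Lemma \ref{lem:volterra}, all other terms extend holomorphically to $w=0$. Put $\Psi(w)=\nu(Y(\tau/2+w))$, which is holomorphic in a small disk cut along $w\ge0$. As $Y$ is even, we get
\begin{equation}\label{pair}
\Psi(w)+\Psi(-w)=\Theta(w)\qquad(\im w<0),
\end{equation}
with $\Theta$ holomorphic near $0$. Taking boundary values at $w$ and at $-w$, for $w>0$, gives
\[
\Psi(w-i0)-\Psi(w+i0)=\Theta(w)-\Theta(-w).
\]
Thus $F$ extends holomorphically to $r$ and satisfies $F\circ\iota_q=-F$, where $\iota_q$ is the local involution $Y(\tau/2+w)\mapsto Y(\tau/2-w)$.

In the coordinate $\zeta=z-r$,
\[
\iota_q(\zeta)=-\zeta+\kappa_q\zeta^2+\cdots,\qquad\kappa_q=Y''(\tau/2)/Y'(\tau/2)^2 .
\]
By \eqref{Y}, $|\kappa_q|\to\infty$ as $q\to\infty$. Choose odd $q,q'\ge q_0$ with $\kappa_q\ne\kappa_{q'}$. Then $P=\iota_q\circ\iota_{q'}$ has the form $\zeta+\kappa\zeta^2+\cdots$ with $\kappa\ne0$. If the lowest nonconstant term of a meromorphic germ $f$ has order $n$, then $f\circ P-f$ has order exactly $n+1$.

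Since $F\circ P=F$, the germ $F$ is constant, and $F\circ\iota_q=-F$ forces $F=0$. By analyticity, $F=0$ on all of $(-r,r)$. So $\nu$ is holomorphic in the disk away from $\pm r$, and meromorphic at $\pm r$ by the growth bound. By \eqref{pair}, $\nu+\nu\circ\iota_q$ and $\nu+\nu\circ\iota_{q'}$ are holomorphic at $r$. Then so is $\nu\circ P-\nu$, and the pole at $r$ is at most simple. The same holds at $-r$, because $\nu(-z)$ satisfies the same hypotheses.

By Schwarz reflection in $|z|=1$, $\nu$ is a rational function whose only possible poles on the sphere are simple poles at the zeros of $D$. Hence $D\nu$ is a linear combination of $z^{-2},\dots,z^2$.
\end{proof}

\section{Proof of Theorem \ref{thm:tail}}\label{sec:tail}

We regard a function of the normal angle $\psi$ as a function on the boundary of the ellipse under consideration. Estimates of the following type go back to \cite{ADK16}; see also \cite{HUA26}.

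\begin{lemma}\label{lem:quadratic}
Let $E'$ be an ellipse near $E$. Suppose that a table $\Omega$ with support function $h_{E'}+n$ has an integrable rational caustic with rotation number $1/q$, $q\ge3$. Then, with $D$ and $A_{q,m}$ taken for $E'$,
\[
|A_{q,m}(n/\sqrt D)|\le Cq^2\|n\|_{C^1}^2\qquad(m\ne0),
\]
where $C$ depends only on $E$.
\end{lemma}

\begin{proof}
We use the generating function $S_h(x,y)=2h(\frac{x+y}2)\sin\frac{y-x}2$ of Bialy and Mironov (see \cite{BM22}), which is linear in $h$. By \eqref{delta}, $\partial_xS_h=\delta_--h(x)$ and $\partial_yS_h=h(y)-\delta_+$. Let $g$ be an invariant graph with induced map $f$. The gradient of $\int_x^y(h-g)-S_h(x,y)$ vanishes on the curve $y=f(x)$. By \eqref{dxy}, for $0\le y-x\le2\pi$ this function equals a constant plus
\[
\Delta_h(x,y)=\int_{f(x)}^y\int_x^{f^{-1}(y')}\frac R2\,dx'\,dy'\ \ge0 .
\]
For a chain $\mathbf x=(x_0\le\dots\le x_q=x_0+2\pi)$, it follows that
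\[
\mathcal A_h(\mathbf x):=\sum_jS_h(x_j,x_{j+1})=\mathcal L_h-\sum_j\Delta_h(x_j,x_{j+1}),
\]
with a constant $\mathcal L_h$. We apply this to the graphs with rotation number $1/q$ of $\Omega$ and of $E'$. In both cases $f^q(x)=x+2\pi$. So for every $x_0$, the maximum of $\mathcal A_h$ over chains starting at $x_0$ is $\mathcal L_h$.

From now on $f$ is the map of $E'$. Since $\sin\theta=\lambda/\sqrt D$ and $\lambda$ is comparable to $1/q$, the map $f$ is uniformly bi-Lipschitz and $|f'-1|\le C/q$. Let $\varepsilon=|y-f(x)|$. The domain of integration in $\Delta_{h_{E'}}$ contains a square of side $c\varepsilon$. If $q\varepsilon$ is small, then $R\ge c/q$ on this square. In all cases, the integral of $R$ over it is at least $c\varepsilon^3$. Hence $\Delta_{h_{E'}}(x,y)\ge c\varepsilon^2/q$.

Let $\bar{\mathbf x}=(f^j(x_0))_j$, and let $\mathbf x$ be any chain starting at $x_0$. Put $\varepsilon_j=|x_{j+1}-f(x_j)|$ and $s=\sum\varepsilon_j$. Then
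\[
|x_j-\bar x_j|\le Cs,\qquad|(x_{j+1}-x_j)-(\bar x_{j+1}-\bar x_j)|\le\varepsilon_j+Cs/q .
\]
As the steps of $\bar{\mathbf x}$ are $O(1/q)$, this gives $|\mathcal A_n(\mathbf x)-\mathcal A_n(\bar{\mathbf x})|\le C\|n\|_{C^1}s$. By the Cauchy--Schwarz inequality, $\mathcal A_{h_{E'}}(\mathbf x)\le\mathcal L_{h_{E'}}-cs^2/q^2$. Maximizing $\mathcal A_{h_{E'}}+\mathcal A_n$ over $\mathbf x$, we obtain
\[
0\le\mathcal L_{h_{E'}+n}-\mathcal L_{h_{E'}}-\mathcal A_n(\bar{\mathbf x})\le Cq^2\|n\|_{C^1}^2 .
\]
Now $\mathcal A_n(\bar{\mathbf x})$ is $2q\lambda$ times the average of $n/\sqrt D$ over the reflection points of the orbit, and $q\lambda$ is comparable to $1$. The numbers $A_{q,m}(n/\sqrt D)$ are Fourier coefficients of this average with nonzero index, so the lemma follows.
\end{proof}

Let $\mathcal T$ be the tangent space at $h_E$ to the five dimensional family of support functions of ellipses. Varying the quadratic equation of $\partial E$ shows that $\mathcal T$ consists of the functions $n$ for which $\sqrt D\,n$ is a trigonometric polynomial in $\varphi$ of degree at most $2$.

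Suppose that Theorem \ref{thm:tail} fails. Then there are tables $\Omega_i$, not ellipses, which have the required caustics and satisfy $h_{\Omega_i}\to h_E$ in $C^7$. By the inverse function theorem there are ellipses $E_i\to E$ such that $n_i=h_{\Omega_i}-h_{E_i}$ is orthogonal to $\mathcal T$ in $L^2(d\psi)$. We have $n_i\ne0$ and $n_i\to0$ in $C^7$. By interpolation,
\[
\|n_i\|_{C^1}^2\le C\|n_i\|_{H^2}^2\le C\|n_i\|_{H^{-3}}\|n_i\|_{H^7}=o(\|n_i\|_{H^{-3}}).
\]
Let $\tilde n_i=n_i/\|n_i\|_{H^{-3}}$. Passing to a subsequence, assume that $\tilde n_i$ converges weakly in $H^{-3}$ to some $n$. By Lemma \ref{lem:quadratic} applied to $E_i$,
\begin{equation}\label{small}
\sup_{q\ge q_0,\ m\ne0}q^{-2}\,|A_{q,m}(\tilde n_i/\sqrt D)|\longrightarrow0,
\end{equation}
where $D$ and $A_{q,m}$ refer to $E_i$. For fixed $q$ and $m$, the densities defining these functionals converge in $C^\infty$. So $n/\sqrt D$ satisfies the hypotheses of Theorem \ref{thm:linear} on $E$, and $n\in\mathcal T$. Since $n$ is also orthogonal to $\mathcal T$, it is zero.

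Now apply \eqref{fredholm} on $E_i$ to $\tilde n_i/\sqrt D$. The left side is bounded away from zero. The first sum on the right tends to zero by \eqref{small}, and the second by weak convergence. This contradiction proves Theorem \ref{thm:tail}.

\appendix
\section{Caustics and invariant graphs}\label{app:graphs}

Here we prove Lemma \ref{lem:graphs}. For smooth twist maps, the relation between rational integrability and continuous foliations is known; see \cite[Remark 1.18]{AMS23} and \cite[Appendix D]{KKZ24}. We give the argument because our map is only Lipschitz.

\smallskip
(1) Let $l_\phi$ be the positively oriented supporting line of the caustic with outer normal $N_\phi$. If $\phi'-\phi>0$ is small, then $l_\phi$ and $l_{\phi'}$ cross at distance $O(\phi'-\phi)$ from the caustic, hence in a fixed compact subset of $\Omega$. The radial projection of $\partial\Omega$ from a point of that subset to the unit circle is uniformly bi-Lipschitz. So the arc length coordinates $s$ of the forward and backward endpoints of $l_\phi$ are increasing bi-Lipschitz functions of $\phi$, of degree one. Let $x(s)$ and $y(s)$ be their inverses, lifted so that $0<y-x<2\pi$.

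By the definition of a caustic, the outer normal has angle $\psi(s)=(x(s)+y(s))/2$ for all but countably many $s$. This function is increasing and bi-Lipschitz, and $\rho=ds/d\psi$. Thus $\Omega$ is pinched, and $T(l_{x(s)})=l_{y(s)}$.

\smallskip
(2) Let $x<x'$ be close, $y=f(x)$ and $y'=f(x')$. By \eqref{dxy},
\begin{align*}
g(x')-g(x)&\ge\delta_-(x',y)-\delta_-(x,y)\ge-C(x'-x),\\
g(y')-g(y)&\le\delta_+(x,y')-\delta_+(x,y)\le C(y'-y),
\end{align*}
with $C$ independent of $g$. So $g$ is $C$-Lipschitz. Then $f$ is bi-Lipschitz, because $T$ is locally bi-Lipschitz.

\smallskip
For the remaining parts, extend $T$ by the identity to $\{\delta=0\}$, and allow limits of graphs to touch this circle. The map $T$ preserves the region below an invariant graph, so the maximum and the minimum of two invariant graphs are invariant. By \eqref{dxy}, $g_1(x)<g_2(x)$ if and only if $f_1(x)<f_2(x)$. We need the following fact.

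\smallskip
$(*)$ \emph{If two distinct invariant graphs $g_1\le g_2$ have the same rotation number, then it is rational.}

\smallskip
Indeed, if the graphs are disjoint, then $f_1<f_2$, which is impossible for a common irrational rotation number \cite[Section 11.1]{KH95}. If they meet, then $T$ permutes the components of $\{g_1<\delta<g_2\}$ and preserves their areas. So each component is periodic, and the endpoints of its projection to $\T$ are periodic points.

\smallskip
(3) For a caustic collar, the support functions of the leaves depend continuously on $b$, and the claim follows from the intermediate value theorem.

Let $\Omega$ be $q_0$-rationally integrable. Let $g_\omega$ be the graph of periodic points with rational rotation number $\omega\in[0,1/q_0)$, where $g_0=0$. These graphs are disjoint and increase with $\omega$. Consider a point of $\mathcal M$ which lies below one of them and on none of them. Let $g^-$ be the supremum of the graphs $g_\omega$ passing below it, and $g^+$ the infimum of those passing above it. By (2), $g^\pm$ are invariant graphs. They have the same rotation number, by its continuity.

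Suppose that $g^-\ne g^+$. By $(*)$ this rotation number is some $p/q$, and one of $g^\pm$ equals $g_{p/q}$. Then $\phi\circ T^q-\phi-2\pi p$ has a strict constant sign on the invariant open set $\{g^-<\delta<g^+\}$. Its Birkhoff sums under $T^q$ are bounded by $2\pi$ in absolute value, by comparison with the maps induced on $g^\pm$. Integrating these sums gives a contradiction. So $g^-=g^+$. This graph contains the given point, and it lies in $\mathcal M$ since $g^-\ge g_\omega$ for some $\omega>0$.

\smallskip
(4) By compactness, the minimum $\bar g$ of a suitable finite set of invariant graphs is less than $\delta_*$. The invariant graphs $g\le\bar g$ cover $\{0<\delta\le\bar g\}$. We claim that they are pairwise disjoint.

If two distinct ones meet, then their minimum $g_1$ and maximum $g_2$ have the same rotation number, which is some $p/q$ by $(*)$. Each point of $U=\{g_1<\delta<g_2\}$ lies on an invariant graph between $g_1$ and $g_2$, and on such a graph recurrent points are periodic. By Poincar\'e recurrence and continuity, $\phi\circ T^q=\phi+2\pi p$ on $U$. Take two points of $U$ with the same $\phi$, and invariant graphs $g_3\le g_4$ through them. Then $f_3^q(\phi)<f_4^q(\phi)$, a contradiction.

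Label these graphs by $b=g(0)/\bar g(0)$. For each $\phi$, the map $b\mapsto g_b(\phi)$ is an increasing bijection of $(0,1)$ onto $(0,\bar g(\phi))$, hence a homeomorphism. Together with (2), this shows that $\{0<\delta<\bar g\}$ is a foliated annulus. \qed

\section{The formal first integral}\label{app:formal}

Here we prove Lemma \ref{lem:formal}. We first recall a standard fact. If a differential polynomial $P$ of weight at most $w$ has integral zero for every positive $\rho\in C^\infty(\T)$, then $P=Q'$ with $Q$ of weight at most $w-1$. Indeed, let $\rho^{(n)}$ be the highest derivative in $P$. If $n=0$, constant functions $\rho$ show that $P=0$. If $n\ge1$, the variational derivative of $\int P$ vanishes, and the coefficient of $\rho^{(2n)}$ in it is $\pm\partial^2P/\partial(\rho^{(n)})^2$. So $P=P_1\rho^{(n)}+P_2$, with $P_1,P_2$ of order less than $n$. Integrating $P_1$ termwise with respect to $\rho^{(n-1)}$ gives $Q_1$ of weight at most $w-1$ such that $P-Q_1'$ has order less than $n$. The fact follows by induction.

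We have $\delta_-(\psi,\theta)=\delta_+(\psi,-\theta)$, so $E_N$ is odd in $\theta$. Moreover
\[
\delta_+=\tfrac12\rho\theta^2+\tfrac16\rho'\theta^3+\cdots,
\]
where the coefficient of $\theta^n$ has weight at most $n-2$. If each $c_j$ has weight at most $2j-2$, then the coefficient of $\theta^n$ in $E_N$ also has weight at most $n-2$. The term $c_N\delta^N$ contributes to $E_N$ the quantity
\begin{equation}\label{transport}
2^{1-N}\rho^{2N/3}\big(\rho^{N/3}c_N\big)'\,\theta^{2N+1}+O(\theta^{2N+3}).
\end{equation}
So $c_1=\rho^{-1/3}$ settles the case $N=1$.

Suppose that $E_{N-1}=\beta\,\theta^{2N+1}+O(\theta^{2N+3})$, where $\beta$ has weight at most $2N-1$. Identity \eqref{area} uses only \eqref{dxy}, so it holds for every positive periodic $\rho$ when $F$ is supported near $\delta=0$. Apply it to $F=\chi(I_{N-1}/t^2)$, restricted to small $\delta$, where $\chi\in C_c^\infty(0,\infty)$ is nonnegative and nonzero. Put $\theta=ts$ and let $t\to0$. The leading term gives
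\[
\int_\T\int_0^\infty\chi'\big(\tfrac12\rho^{2/3}s^2\big)\,\beta\rho\,s^{2N+2}\,ds\,d\psi=0 .
\]
The inner integral is a nonzero constant times $\rho^{-2N/3}\beta$. Hence $\rho^{-2N/3}\beta=Q'$, with $Q$ of weight at most $2N-2$. By \eqref{transport}, the choice $c_N=-2^{N-1}\rho^{-N/3}Q$ completes the induction. \qed

\begin{thebibliography}{99}

\bibitem{AMS23} M.-C. Arnaud, J. E. Massetti and A. Sorrentino, \emph{On the fragility of periodic tori for families of symplectic twist maps}, arXiv:2202.00313.

\bibitem{ADK16} A. Avila, J. De Simoi and V. Kaloshin, \emph{An integrable deformation of an ellipse of small eccentricity is an ellipse}, Ann. of Math. 184 (2016), 527--558.

\bibitem{BIA93} M. Bialy, \emph{Convex billiards and a theorem by E. Hopf}, Math. Z. 214 (1993), 147--154.

\bibitem{BM22} M. Bialy and A. E. Mironov, \emph{The Birkhoff--Poritsky conjecture for centrally-symmetric billiard tables}, Ann. of Math. 196 (2022), 389--413.

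\bibitem{CF88} S.-J. Chang and R. Friedberg, \emph{Elliptical billiards and Poncelet's theorem}, J. Math. Phys. 29 (1988), 1537--1550.

\bibitem{HUA26} G. Huang, \emph{Interior caustics and rigidity near noncircular ellipses}, arXiv:2610.24848.

\bibitem{HK19} G. Huang and V. Kaloshin, \emph{On the finite dimensionality of integrable deformations of strictly convex integrable billiard tables}, Mosc. Math. J. 19 (2019); arXiv:1809.09341.

\bibitem{HKS18} G. Huang, V. Kaloshin and A. Sorrentino, \emph{Nearly circular domains which are integrable close to the boundary are ellipses}, Geom. Funct. Anal. 28 (2018), 334--392.

\bibitem{HUB87} A. Hubacher, \emph{Instability of the boundary in the billiard ball problem}, Comm. Math. Phys. 108 (1987), 483--488.

\bibitem{KKZ24} V. Kaloshin, C. E. Koudjinan and K. Zhang, \emph{Birkhoff conjecture for nearly centrally symmetric domains}, Geom. Funct. Anal. 34 (2024); arXiv:2306.12301.

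\bibitem{KS18} V. Kaloshin and A. Sorrentino, \emph{On the local Birkhoff conjecture for convex billiards}, Ann. of Math. 188 (2018), 315--380.

\bibitem{KH95} A. Katok and B. Hasselblatt, \emph{Introduction to the Modern Theory of Dynamical Systems}, Cambridge University Press, 1995.

\bibitem{KOV21} I. Koval, \emph{Local strong Birkhoff conjecture and local spectral rigidity of almost every ellipse}, arXiv:2111.12171.

\bibitem{LAZ73} V. F. Lazutkin, \emph{The existence of caustics for a billiard problem in a convex domain}, Math. USSR Izv. 7 (1973), 185--214.

\bibitem{MM82} S. Marvizi and R. Melrose, \emph{Spectral invariants of convex planar regions}, J. Differential Geom. 17 (1982), 475--502.

\bibitem{MAT82} J. N. Mather, \emph{Glancing billiards}, Ergodic Theory Dynam. Systems 2 (1982), 397--403.

\bibitem{OAI26a} OpenAI, \emph{Continuous phase foliations create analytic caustic collars}, preprint, 24 September 2026, github.com/openai/math, result 147.

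\bibitem{OAI26b} OpenAI, \emph{Rigidity of smooth billiards with a continuous caustic collar}, preprint, 24 September 2026, github.com/openai/math, result 147.

\bibitem{PSU23} G. P. Paternain, M. Salo and G. Uhlmann, \emph{Geometric Inverse Problems}, Cambridge University Press, 2023.

\bibitem{POR50} H. Poritsky, \emph{The billiard ball problem on a table with a convex boundary---an illustrative dynamical problem}, Ann. of Math. 51 (1950), 446--470.

\bibitem{TAB05} S. Tabachnikov, \emph{Geometry and Billiards}, American Mathematical Society, 2005.

\end{thebibliography}

\end{document}
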